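\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thr}{Main theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{de}{Definition}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ii}{\mathfrak i}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bw}{\mathbf w}
\newcommand{\bg}{\mathbf g}
\newcommand{\ol}{\overline}
\newcommand{\vv}[1]{\langle #1\rangle}

\begin{document}
\title{\bf\large FINITE DETERMINACY OF SINGULARITIES\\ BY MIXED MULTIPLICITIES}
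\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\centerline{\parbox[c]{11.5cm}{\small ABSTRACT: Let $(A,\m)$ be a normal isolated complex singularity of dimension at least three, defined over $\Qb$. We prove that $A$ has finitely many $\m$-primary ideals whose table of mixed multiplicities occurs in no other unmixed singularity, apart from the Galois conjugates of $A$. For a normal singularity that is not necessarily isolated, in any characteristic, the set of all such tables determines the ring when the algebraically closed residue field is uncountable or algebraic over its prime field. The proofs use joint reductions to recover the ring operations from mixed multiplicities. Both results fail in dimension two.}}

\section{Introduction}
{\renewcommand{\thefootnote}{}\footnotetext{{\it Mathematics Subject Classification} (2020): Primary 13H15. Secondary 13B22, 14B05.\\ {\it Key words and phrases}: Mixed multiplicity, joint reduction, integral closure, finite determinacy.}}

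Let $I_1,\ldots,I_s$ be $\m$-primary ideals of a $d$-dimensional noetherian local ring $(A,\m)$. The Hilbert--Samuel multiplicity of a product of their powers is a polynomial in the exponents,
\begin{equation}\label{poly}
e(I_1^{n_1}\cdots I_s^{n_s})=\sum_{k_1+\cdots+k_s=d}\frac{d!}{k_1!\cdots k_s!}\,e(I_1^{[k_1]},\ldots,I_s^{[k_s]})\,n_1^{k_1}\cdots n_s^{k_s},
\end{equation}
and the positive integers $e(I_1^{[k_1]},\ldots,I_s^{[k_s]})$ are the {\it mixed multiplicities} of these ideals. Here $I^{[k]}$ stands for $I$ repeated $k$ times.

Much of multiplicity theory asks what such integers can detect. Rees in 1961 \cite{Re1} showed that multiplicity detects integral dependence. Teissier in 1973 \cite{Te1} expressed the Milnor numbers $\mu^*$ of the general linear sections of a hypersurface as mixed multiplicities, and deduced Whitney equisingularity from their constancy. Teissier \cite{Te2}, Rees and Sharp \cite{RS}, and Katz \cite{Ka} proved that mixed multiplicities decide whether two $\m$-primary ideals have the same integral closure. Polini, Trung, Ulrich and Validashti in 2020 \cite{PTUV} extended Rees's criterion to arbitrary ideals.

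The link between these numbers and the elements of the ring was found by Rees in 1984 \cite{Re2}: a mixed multiplicity equals the multiplicity of any joint reduction. Swanson \cite{Sw} proved the converse. Viet, Dinh and Thanh \cite{VDT} carried Rees's formula over to arbitrary ideals under a height condition; see \cite{TV,FJ} for later work.

These results compare ideals of one ring, or members of one family. We ask how much mixed multiplicities say about the ring itself.

\begin{de}
A {\it singularity} is a complete noetherian local ring that is unmixed (all associated primes have the same dimension) and has an algebraically closed residue field. It is {\it isolated} if it is regular away from the maximal ideal. We write $\Sigma(A)$ for the set of all polynomials (\ref{poly}) that arise from finitely many $\m$-primary ideals of $A$.
\end{de}

Thus $\Sigma(A)$ is a countable set of integer polynomials, with no record of the ideals that produced them. Isomorphisms below are isomorphisms of rings. A singularity is {\it defined over} $\Qb$ if it is isomorphic to a quotient of $\C[[T_1,\ldots,T_n]]$ by series with algebraic coefficients.

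\begin{thr}[see Theorem \ref{main}]
Let $A$ be a normal singularity of dimension $d\ge3$ with residue field $k$.
\begin{enumerate}[\rm(i)]
\item Assume that $k=\C$ and that $A$ is isolated and defined over $\Qb$. Then there is a single polynomial $P\in\Sigma(A)$ such that every singularity $B$ with residue field $\C$ and $P\in\Sigma(B)$ is isomorphic to $A$. Conversely, an isolated $A$ with $k=\C$ that has such a polynomial is defined over $\Qb$.
\item Assume that $k$ is uncountable or algebraic over its prime field. Then every singularity $B$ with residue field $k$ and $\Sigma(A)\subseteq\Sigma(B)$ is isomorphic to $A$.
\end{enumerate}
\end{thr}

The ring $B$ is not assumed to be reduced or Cohen--Macaulay, and its embedding dimension is not bounded in advance. Part (ii) includes mixed characteristic. Part (i) says that finitely many integers see analytic moduli, which equisingularity invariants ignore. For example, the isolated singularities $T_0^4+\cdots+T_3^4+\lambda T_0T_1T_2T_3=0$ all have the same $\mu^*$, yet each one with $\lambda\in\Qb$ is singled out by one table of mixed multiplicities. The hypothesis $d\ge3$ cannot be dropped (see Remark \ref{dimtwo}).

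The earlier complete invariants known to us are of a different kind. Mather and Yau \cite{MY} determine an isolated hypersurface singularity by an algebra. Invariants of embedded germs built from families of Monge--Amp\`ere masses were proposed in \cite{Ph}, and their completeness is treated in \cite{MA}. Bogomolov and Tschinkel \cite{BT} and Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} reconstruct function fields and projective varieties from an isomorphism of infinite structures.

A table of integers provides no such isomorphism. We therefore study maps of ideals that preserve mixed multiplicities and need not be surjective, and prove that each comes from a ring homomorphism (Theorem \ref{rigid}). The key point is that inclusions of ideals, principal divisors and reduced curves are forced by numerical identities (Lemma \ref{one}, Lemma \ref{star} and Proposition \ref{chain}). Addition and multiplication are then read off from a plane of divisors. This step adapts the fundamental theorem of projective geometry (see \cite{OS} for rings), which is also the tool of \cite{BT,KLOS}. The passage to finite tables uses limits of local rings modelled on the cataproducts of Schoutens \cite{Sc}; see \cite{CL} for another use of these in multiplicity theory.

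Section 2 gives the numerical criteria. Section 3 proves the theorem on maps of ideals, and Section 4 deduces the main theorem.

\section{Joint Reductions and Transversal Sequences}

In this section $(R,\m)$ is a singularity of dimension $d\ge3$. Throughout the paper, {\it primary} means primary to the maximal ideal, a bar over an ideal denotes integral closure, and s.o.p.\ means system of parameters. We use two elementary facts freely \cite[Chapter 6]{HS}: $\bigcap_N\ol{I+\m^N}=\ol I$, and
\begin{equation}\label{nak}
J\subseteq\ol{I+\m J}\quad\Longrightarrow\quad J\subseteq\ol I.
\end{equation}
Elements $x_i\in I_i$ form a {\it joint reduction} of primary ideals $I_1,\ldots,I_d$ if $\sum_ix_i\prod_{j\ne i}I_j$ is a reduction of $I_1\cdots I_d$. The following results hold for primary ideals in every complete equidimensional local ring of dimension $d\ge2$ with infinite residue field (see \cite[Chapters 11 and 17]{HS}).

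\begin{enumerate}[(M1)]
\item The number $e(I_1,\ldots,I_d)$ is symmetric and depends only on the $\ol{I_i}$. In each argument it turns products into sums and reverses inclusions.
\item Every s.o.p.\ $\bx$ with $x_i\in I_i$ satisfies $e(\bx)\ge e(I_1,\ldots,I_d)$. Joint reductions exist, and each is an s.o.p.\ for which equality holds \cite{Re2}.
\item For $y\in I_1$ with image in a suitable non-empty Zariski open subset of $I_1/\m I_1$, the element $y$ is a parameter and $e(I_1,\ldots,I_d)=e(I_2,\ldots,I_d;R/(y))$ (\cite{Te1}; see \cite[Proposition 2.3]{VDT} for the open set).
\item If $J\subseteq I$ and $e(J)=e(I)$, then $\ol J=\ol I$ \cite{Re1}.
\item The numbers $e_i=e(I^{[i]},J^{[d-i]})$ satisfy $e_i^2\le e_{i-1}e_{i+1}$. If $e_0=\cdots=e_d$, then $\ol I=\ol J$ \cite{Te2,RS,Ka}.
\end{enumerate}

\begin{lemma}\label{power}
Every primary ideal $I$ satisfies $\m^{e(I)}\subseteq\ol I$.
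\end{lemma}

\begin{proof}
The positive integers $e(I+\m^j)$ are non-decreasing in $j$ and at most $e(I)$. So $e(I+\m^j)=e(I+\m^{j+1})$ for some $j\le e(I)$. Apply (M4) and (\ref{nak}).
\end{proof}

In dimension at least three, mixed multiplicities can force an inclusion.

\begin{lemma}\label{one}
Let $I,J$ be primary ideals. Then $\ol I=\ol{J+(y)}$ for some $y\in\m$ if and only if $e(I^{[i]},J^{[d-i]})=e(I)$ for $1\le i\le d$.
\end{lemma}

\begin{proof}
For necessity we may assume that $I=J+(y)$. This equality persists when $y$ is replaced by a general element of $I$. As $I$ and $J$ coincide in $R/(y)$, the identities follow from (M3).

Conversely, assume the identities, put $H=I+J$, and take $y\in I$ general. In the equidimensional ring $R/(y)$, of dimension $d-1\ge2$, all mixed multiplicities of $I$ and $J$ equal $e(I)$. By (M5), the ideals $I,J,H$ have the same integral closure there. Hence
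$$e(I,H^{[d-1]})=e(I^{[2]},H^{[d-2]})=e(I).$$
The inequality in (M5) gives $e(H)\ge e(I)$, so $J\subseteq\ol I$ by (M4). Finally $e(J+(y))\le e(J;R/(y))=e(I)$, and (M4) applies again.
\end{proof}

\begin{definition}
A part $x_1,\ldots,x_r$ of an s.o.p.\ is {\it transversal} if it generates $\p R_\p$ for every minimal prime $\p$ of $(x_1,\ldots,x_r)$. For a sequence $\bx=x_1,\ldots,x_{d-1}$ in $\m$ and a primary ideal $I$, put
$$\deg_\bx(I)=\inf\{e(\bx,h)\mid h\in I\text{ and }\bx,h\text{ is an s.o.p.}\}.$$
\end{definition}

Transversality depends only on the ideal generated. It passes to subsequences, because every minimal prime of a subsequence lies in a minimal prime of the whole sequence. The degree is finite exactly when $\bx$ is part of an s.o.p. In that case the associativity formula gives
\begin{equation}\label{assoc}
\deg_\bx(I)=\sum_\p e(\bx;R_\p)\,v_\p(I).
\end{equation}
Here $\p$ runs over the minimal primes of $(\bx)$, and $v_\p$ is the valuation, with value group $\mathbb Z$, of the normalization of $R/\p$.

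\begin{lemma}\label{degree}
Let $\bx=x_1,\ldots,x_{d-1}$ be a sequence in $\m$, let $I,H$ be primary ideals, and put $\delta=e((x_1)+H,\ldots,(x_{d-1})+H,I)$. Then $\delta\le\deg_\bx(I)$, with equality if $H\subseteq\m^{\delta+1}$.
\end{lemma}

\begin{proof}
The inequality is (M2). Let $\by,h$ be a joint reduction of the $d$ ideals, so that $e(\by,h)=\delta$. If $H\subseteq\m^{\delta+1}$, Lemma \ref{power} gives $(\by,h)\subseteq(\bx,h)+\m\,\ol{(\by,h)}$. By (\ref{nak}), the sequence $\bx,h$ is an s.o.p.\ of multiplicity at most $\delta$.
\end{proof}

\begin{proposition}\label{chain}
Let $\bx=x_1,\ldots,x_{d-1}$ be part of an s.o.p.
\begin{enumerate}[\rm(i)]
\item If $\bx$ is transversal, there are primary ideals $I_0\supseteq\cdots\supseteq I_s=\m I_0$ with
\begin{equation}\label{steps}
\deg_\bx(I_{j+1})=\deg_\bx(I_j)+1\qquad(0\le j<s).
\end{equation}
\item Assume that primary ideals $I_0\supseteq\cdots\supseteq I_s$ satisfy {\rm(\ref{steps})} and $I_s\subseteq\ol{\m I_0}$. Then $\bx$ is transversal. Moreover, for each minimal prime $\p$ of $(\bx)$ there is a step of the chain at which $v_\p$ increases by one and the other valuations in {\rm(\ref{assoc})} do not change.
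\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $C=R/\sqrt{(\bx)}$, with normalization $C'$. By (\ref{assoc}), $\deg_\bx(I)=\ell(C'/IC')$. Let $\mathfrak c$ be the product of $\m$ and the conductor, and choose a composition series of $C'$-ideals $\mathfrak c=\mathfrak c_0\supset\cdots\supset\mathfrak c_s=\m\mathfrak c$. These are also ideals of $C$. Let $I_j$ be the preimage of $\mathfrak c_j$ in $R$ for $j<s$, and put $I_s=\m I_0$.

(ii) Since $v_\p(I_s)>v_\p(I_0)$, some step increases $v_\p$. No term of (\ref{assoc}) decreases at that step, and the sum increases by one. This proves the last assertion and shows that $e(\bx;R_\p)=1$. The ring $R_\p$ is formally unmixed, hence regular by Nagata's criterion \cite[(40.6)]{Na}. Therefore $\ell(R_\p/(\bx))=1$.
\end{proof}

We obtain transversal sequences from the local Bertini theorem of Flenner and Trivedi \cite{Fl,Tr}. It states that a primary ideal of a noetherian local ring contains an element that avoids finitely many given non-maximal primes and lies in $\p^{(2)}$ for no non-maximal prime $\p$.

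\begin{lemma}\label{bertini}
Assume that $R$ is normal.
\begin{enumerate}[\rm(i)]
\item Given $N$ and finitely many transversal sequences of the same length $r\le d-2$, some $x\in\m^N$ extends each of them to a transversal sequence. One can choose $x$ outside finitely many non-maximal primes, each containing one of the sequences.
\item If $x,y$ is transversal, there is $M$ such that every pair congruent to $x,y$ modulo $\m^M$ is transversal.
\item The transversal elements are dense in $\m$ for the $\m$-adic topology.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $C$ be the quotient of $R$ by the intersection of the ideals generated by the sequences. It is equidimensional of dimension at least two and generically reduced, so it is regular at all but finitely many primes of height one. Apply the Bertini theorem to $\m^NC$, avoiding these primes, the minimal primes and the given primes. Then $x$ generates the maximal ideal of $C_\p$ for each height one prime $\p$ containing it, which proves (i).

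(ii) Extend the pair to a transversal sequence $\bx$ of length $d-1$. Take a chain as in Proposition \ref{chain}(i) and $M>\deg_\bx(I_s)$. By Lemma \ref{degree} with $H=\m^M$, the degrees of the $I_j$ do not change when $\bx$ is changed modulo $\m^M$. Apply Proposition \ref{chain}(ii).

(iii) Let $0\ne x\in\m$. Choose $g\in\m^N$ by the Bertini theorem, outside the minimal primes of $(x)$ and the finitely many singular primes of height two. At a minimal prime $\p$ of $(x,g)$ the ring $R_\p$ is regular and $g\notin\p^2R_\p$. So the $\lambda\in R$ with $x+\lambda g\in\p^2R_\p$ lie in at most one residue class modulo $\m$. Choose $\lambda$ outside these finitely many classes. Every minimal prime of $x+\lambda g$ lies in some such $\p$, and $R_\p/(x+\lambda g)$ is regular. Hence $x+\lambda g$ is transversal.
\end{proof}

We shall also need the ideal $\fa(R)=\prod_{i<d}\mathrm{Ann}\,H^i_\m(R)$. It defines the non-Cohen--Macaulay locus, and for every part $x_1,\ldots,x_j$ of an s.o.p.,
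\begin{equation}\label{colon}
\fa(R)\cdot\big((x_1,\ldots,x_{j-1}):x_j\big)\subseteq(x_1,\ldots,x_{j-1});
\end{equation}
see \cite[Section 8.1]{BH}.

\section{Maps Preserving Mixed Multiplicities}

A {\it scalar extension} is a flat local homomorphism $\sigma:(A,\m)\to(B,\n)$ of complete local rings with $\sigma(\m)B=\n$. It preserves mixed multiplicities.

For an algebraically closed field $k$, let $W(k)$ be the ring of Witt vectors if $\mathrm{char}\,k>0$, and $k$ itself otherwise. Write $A=W(k)[[T]]/\mathfrak b$, where $k=A/\m$ and $T$ is a finite set of variables. For an embedding of $k$ in an algebraically closed field $l$, put $A_l=W(l)[[T]]/(\mathfrak b)$. By Cohen's structure theory, a local homomorphism from $A$ to a complete local ring with residue field $l$ extends to $A_l$, inducing the identity on $l$. It is a scalar extension exactly when the extended map is an isomorphism.

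The map $A\to A_l$ is formally smooth, hence regular \cite{An}. So $A_l$ is normal, or isolated, if and only if $A$ is. Applying this to the normalizations of the rings $A/\q$, $\q\in\mathrm{Ass}\,A$, shows that $A_l$ is unmixed if $A$ is.

\begin{theorem}\label{rigid}
Let $(A,\m)$ and $(B,\n)$ be singularities of dimension $d\ge3$, with $A$ normal. Let $\Phi$ be any map from primary ideals of $A$ to primary ideals of $B$ such that
$$e(\Phi(I_1),\ldots,\Phi(I_d))=e(I_1,\ldots,I_d)\quad\text{for all }I_1,\ldots,I_d.$$
Then there is a unique scalar extension $\sigma:A\to B$ with $\ol{\Phi(I)}=\ol{\sigma(I)B}$ for all $I$.
\end{theorem}

We keep these hypotheses for the rest of the section and replace each $\Phi(I)$ by its integral closure. Any inclusion of ideals is obtained by adjoining one element at a time, so $\Phi$ preserves inclusions by Lemma \ref{one}. All mixed multiplicities of the pair $\Phi(IJ)$, $\Phi(I)\Phi(J)$ equal $e(IJ)$ by (M1). Hence (M5) gives
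\begin{equation}\label{prod}
\Phi(IJ)=\ol{\Phi(I)\Phi(J)}.
\end{equation}
Put $Q=\Phi(\m)$. Joint reductions let us pass from ideals to elements.

\begin{lemma}\label{star}
To each nonzero $x\in\m$ one can attach $x^*\in\n$ so that the following hold.
\begin{enumerate}[\rm(i)]
\item $\Phi((x)+\m^N)=\ol{(x^*)+Q^N}$ for all large $N$. In particular, $x\in I$ implies $x^*\in\Phi(I)$.
\item If $\bx$ is an s.o.p., then $\Phi((\bx))=\ol{(\bx^*)}$. In particular, $\bx^*$ is an s.o.p.
\item If $f,g$ is part of an s.o.p.\ and $0\ne h\in(f,g)$, then $h^*\in\ol{(f^*,g^*)}$.
\item The ideals $((xy)^*)$ and $(x^*y^*)$ have the same integral closure.
\item If $f,g$ is transversal, so is $f^*,g^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $I_N=(x)+\m^N$ and $J_N=\Phi(I_N)$. The integers $e(I_N,\m^{[d-1]})$ are non-decreasing and bounded by (M2), so they have a constant value $\mu$ for $N\ge N_0$. For such $N$, Lemma \ref{one} gives
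$$e(J_N)=e(I_N)=e(I_N,(\m^N)^{[d-1]})=N^{d-1}\mu.$$
By Chevalley's theorem, $J_{N_1}\subseteq\bigcap_NJ_N+\n^{\mu+1}$ for some $N_1\ge N_0$. Take a joint reduction $y,w_2,\ldots,w_d$ of $J_{N_1},Q,\ldots,Q$, and choose $x^*\in\bigcap_NJ_N$ with $y-x^*\in\n^{\mu+1}$. Since $e(y,\bw)=\mu$, Lemma \ref{power} and (\ref{nak}) show that $\ol{(x^*,\bw)}=\ol{(y,\bw)}$. So for $N\ge N_0$ the outer ideals in
$$(x^*,w_2^N,\ldots,w_d^N)\subseteq(x^*)+Q^N\subseteq J_N$$
both have multiplicity $N^{d-1}\mu$. Apply (M4).

(ii) For large $N$ we have $(\bx^*)+Q^N\subseteq\Phi((\bx))$ and
\begin{align*}
e((\bx^*)+Q^N)&\le e((x_1^*)+Q^N,\ldots,(x_d^*)+Q^N)\\
&=e((x_1)+\m^N,\ldots,(x_d)+\m^N)\le e(\bx).
\end{align*}
By (M4), $\Phi((\bx))=\ol{(\bx^*)+Q^N}$. Intersect over $N$.

(iii) Complete $f,g$ to an s.o.p.\ by elements of $\m^N$. Then (i) and (ii) give $h^*\in\ol{(f^*,g^*)+Q^N}$, and $N$ is arbitrary.

(iv) We have $xy\in((x)+\m^N)((y)+\m^N)\subseteq(xy)+\m^N$. By (i) and (\ref{prod}), it follows that $(xy)^*\in\ol{(x^*y^*)+Q^N}$ and $x^*y^*\in\ol{((xy)^*)+Q^N}$ for large $N$.

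(v) Extend $f,g$ to a transversal sequence $\bx$ of length $d-1$ and take a chain $(I_j)$ as in Proposition \ref{chain}(i). By (i) and Lemma \ref{degree}, used with $H=\m^N$ and with $H=Q^N$ for large $N$, we have $\deg_{\bx^*}(\Phi(I_j))=\deg_\bx(I_j)$. The ideals $\Phi(I_j)$ decrease, and $\Phi(I_s)=\ol{Q\Phi(I_0)}$. So $\bx^*$ is transversal by Proposition \ref{chain}(ii).
\end{proof}

Fix a minimal prime $\q$ of $B$, and let $(D,\fd)$ be the normalization of $B/\q$. It is a normal singularity of dimension $d$ with the same residue field as $B$. We write $\sim$ for equality up to a unit factor. By (iv), $(xy)^*\sim x^*y^*$ in $D$. A transversal pair of $B$ remains transversal in $D$, since $B$ is regular at its minimal primes.

The next lemma replaces exact linear relations, which would require $D$ to be Cohen--Macaulay, by approximate ones.

\begin{lemma}\label{approx}
There are a nonzero $c\in\fa(D)$ and an integer $\rho\ge0$ with the following property. If $a,b\in\fd^{n+\rho}$ is a transversal pair and $h\in\sqrt{(a,b)}$, then $c(h-\alpha a-\beta b)\in\fd^n(a,b)$ for some $\alpha,\beta\in D$.
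\end{lemma}

\begin{proof}
As $D$ is normal, $a,b$ is a regular sequence, and $\fa(D)\cap\fd$ contains a regular sequence $c,c'$. By the Artin--Rees lemma, choose $\rho$ with $(c,c')\cap\fd^{n+\rho}\subseteq\fd^n(c,c')$ for all $n$.

By transversality, $(a,b):h$ lies in no minimal prime of $(a,b)$. So (\ref{colon}) gives
$$ch=\alpha_1a+\beta_1b,\qquad c'h=\alpha_2a+\beta_2b.$$
Then $c'\alpha_1-c\alpha_2\in(b)\subseteq\fd^{n+\rho}$, so this element equals $c'\varepsilon_1-c\varepsilon_2$ with $\varepsilon_i\in\fd^n$. Hence $\alpha_1-\varepsilon_1=c\alpha$ for some $\alpha$. In the same way $\beta_1\equiv c\beta$ modulo $\fd^n$.
\end{proof}

Let $G$ be a finite set of transversal elements of $A$. Call a ring homomorphism $\tau:A\to D/\fd^t$ {\it adapted to} $G$ if $\tau(u)\sim u^*$ for all $u\in G$.

\begin{proposition}\label{plane}
For all $G$ and $t$ there is a homomorphism $A\to D/\fd^t$ adapted to $G$.
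\end{proposition}

\begin{proof}
We may assume that $G\ne\emptyset$. Put $E=D/\fd^t$. Choose $n$ with $\fd^n:c^4\subseteq\fd^t$, and then $N$ with $\ol{\fd^N}\subseteq\fd^{n+\rho}$. Thus $f^*\in\fd^{n+\rho}$ whenever $0\ne f\in\m^N$.

By Lemma \ref{bertini}, choose $x\in\m^N$ with $u,x$ transversal for all $u\in G$, and $y\in\m^N$ with $x,y$ transversal. Take $M\ge N$ as in Lemma \ref{bertini}(ii). Finally choose $z\in\m^M$ that forms a transversal pair with each of $x$, $y$, $x-y$, and avoids the minimal primes of $(x,y)$ and of all $(x,u)$. Then $x,y,z$ is part of an s.o.p., and the following pairs are also transversal:
$$x+rz,\ y+sz\quad(r,s\in A),\qquad\qquad x,\ uz\quad(u\in G).$$

{\it Coordinates.} Put $V=(x^*,y^*,z^*)D$ and consider the increasing ideals
$$L_j=\{h\in D\mid c^jh\in c^jV+\fd^nV\},\qquad0\le j\le3.$$
For $h\in L_3$ choose $\xi\in D^3$ with $c^3(h-\xi_1x^*-\xi_2y^*-\xi_3z^*)\in\fd^nV$. If $h=0$, then $c^3\xi_1\in((y^*,z^*):x^*)+\fd^n$. So $c^4\xi_1\in\fd^n$ by (\ref{colon}), and $\xi_1\in\fd^t$. The same holds for $\xi_2$ and $\xi_3$. Hence $h\mapsto\xi$ is a well-defined $D$-linear map $L_3\to E^3$. When $f^*\in L_3$, denote its image by $\vv f$.

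Let $f,g\in\m^N$ be transversal with $f^*,g^*\in L_j$, $j\le2$. Lemmas \ref{star} and \ref{approx} give
\begin{equation}\label{rule1}
0\ne h\in(f,g)\quad\Longrightarrow\quad h^*\in L_{j+1}\ \text{ and }\ \vv h\in E\vv f+E\vv g.
\end{equation}
Assume further that $j\le1$ and that $\vv f,\vv g$ is part of a basis of $E^3$. Applying (\ref{rule1}) to the pair $h,g$ as well, we get
\begin{equation}\label{rule2}
(h,g)=(f,g)\quad\Longrightarrow\quad\vv h\sim\vv f+\gamma\vv g\ \text{ for a unique }\gamma\in E.
\end{equation}

{\it The ring operations.} Let $X,Y,Z$ be the basis $\vv x,\vv y,\vv z$. By (\ref{rule2}) there are maps $\tau,\tau':A\to E$, vanishing at $0$, with
$$\vv{x+rz}\sim X+\tau(r)Z,\qquad\vv{y+sz}\sim Y+\tau'(s)Z.$$
Since $z\in(x,x+z)$, rule (\ref{rule1}) shows that $\tau(1)$ is a unit, and so is $\tau'(1)$. After rescaling $X$ and $Y$ we have $\tau(1)=\tau'(1)=1$.

For $r,s,u\in A$ apply (\ref{rule2}), with $j=1$, to
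$$x-uy+rz=\big(x+(r+us)z\big)-u(y+sz).$$
We obtain
$$\vv{x-uy+rz}\sim X+\tau(r+us)Z-\beta\big(Y+\tau'(s)Z\big).$$
The left side does not involve $s$, and the coefficient of $X$ on the right is $1$. So $\beta=\beta(u,r)$ is independent of $s$, and comparison with $s=0$ gives
\begin{equation}\label{func}
\tau(r+us)=\tau(r)+\beta(u,r)\tau'(s).
\end{equation}
Taking $r=0$, $s=1$ gives $\beta(u,0)=\tau(u)$. Taking $r=0$, $u=1$ then gives $\tau'=\tau$. So the case $r=0$ says that $\tau$ is multiplicative. By (\ref{rule1}) for the pair $x-y,z$, we have $\vv{x-y+rz}\in E\vv{x-y}+EZ$. Hence $\beta(1,r)=\beta(1,0)=1$, and the case $u=1$ of (\ref{func}) says that $\tau$ is additive.

Finally let $u\in G$. Then $(uz)^*\sim u^*z^*\in V$, so $\vv{uz}\sim u^*Z$. The transversal pairs $x,uz$ and $x,x+uz$ generate the same ideal. By (\ref{rule1}),
$$EX+Eu^*Z=EX+E(X+\tau(u)Z).$$
Thus $\tau(u)E=u^*E$. As $E$ is local, $\tau(u)\sim u^*$.
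\end{proof}

\begin{lemma}\label{cauchy}
Given $s\in A$ and $n$, there are $G$ and $t\ge n$ such that any two homomorphisms $\tau,\tau':A\to D/\fd^t$ adapted to $G$ satisfy $\tau(s)\equiv\tau'(s)$ modulo $\fd^n$.
\end{lemma}

\begin{proof}
Choose a transversal pair $f,g$ with $f^*,g^*\in\fd^n$. As $f^*,g^*$ is a regular sequence in $D$, the Artin--Rees lemma gives $t\ge n$ such that $\alpha f^*+\beta g^*\in\fd^t$ implies $\alpha,\beta\in\fd^n$. Let $G=\{f,g,f+g,f+sg\}$, and write $\tau'(u)=\eta_u\tau(u)$ for $u\in G$, with units $\eta_u$. Expanding $\tau'(f+sg)$ gives
$$(\eta_{f+sg}-\eta_f)\tau(f)+\big(\eta_{f+sg}\tau(s)-\eta_g\tau'(s)\big)\tau(g)=0.$$
Both coefficients vanish modulo $\fd^n$, so $\eta_f\tau(s)\equiv\eta_g\tau'(s)$. The same computation with $1$ in place of $s$ gives $\eta_f\equiv\eta_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Proposition \ref{plane} and Lemma \ref{cauchy}, the adapted homomorphisms converge pointwise, as $G$ and $t$ grow, to a ring homomorphism $\sigma:A\to D$. Ideals of $D$ are closed, so $\sigma(u)\sim u^*$ for every transversal $u$. By Lemma \ref{bertini}(iii), a minimal reduction of a primary ideal $I$ is generated by an s.o.p.\ $\bx$ whose members are transversal elements. We have $\Phi(I)=\Phi((\bx))$ by (M4), so Lemma \ref{star}(ii) gives
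$$\ol{\sigma(I)D}=\ol{(\bx^*)D}=\ol{\Phi(I)D}.$$
In particular $\sigma(\m)D$ is primary. Let $l=B/\n$. The extension $A_l\to D$ of $\sigma$ is then finite. It is injective because $A_l$ is a normal domain of dimension $d$. If $r_\q$ denotes its rank, then $e(QD)=r_\q e(\m)$. Summing over the minimal primes of $B$, we find
$$e(\m)=e(Q)=\sum_\q\ell(B_\q)\,r_\q\,e(\m).$$
So there is only one $\q$, and $\ell(B_\q)=r_\q=1$. Being unmixed, $B$ is a domain, and its normalization is $D=A_l$. Transversal elements generate $\m$, and $\sigma(u)\sim u^*\in\n$ for these. Thus $\n D=\fd$, and $B=D$ by Nakayama's lemma.

If $\sigma'$ also induces $\Phi$, then $\ol{(\sigma'(u))+Q^N}=\ol{(u^*)+Q^N}$ for every nonzero $u\in\m$ and all large $N$. Hence $\sigma'(u)\sim u^*$, and $\sigma'=\sigma$ by Lemma \ref{cauchy}.
\end{proof}

\section{Mixed Multiplicities of Singularities}

We now pass from maps of ideals to tables of integers.

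\begin{theorem}\label{main}
Let $A$ be a normal singularity of dimension $d\ge3$ with residue field $k$.
\begin{enumerate}[\rm(i)]
\item Let $k=\C$ and let $A$ be isolated. Then $A$ is defined over $\Qb$ if and only if there is $P\in\Sigma(A)$ such that every singularity $B$ with residue field $\C$ and $P\in\Sigma(B)$ is isomorphic to $A$.
\item Let $k$ be uncountable or algebraic over its prime field. Then every singularity $B$ with residue field $k$ and $\Sigma(A)\subseteq\Sigma(B)$ is isomorphic to $A$.
\end{enumerate}
\end{theorem}

Both parts rest on one construction. Let $A$ be any normal singularity of dimension $d\ge3$, and let $F$ run over the finite sets of primary ideals of $A$ with $\m\in F$. Suppose that for each $F$ we have a singularity $(B_F,\n_F)$ of dimension $d$ and integrally closed primary ideals $\Phi_F(I)$, $I\in F$, with the same mixed multiplicities as the ideals $I$. Then $e(\n_F)\le e(\Phi_F(\m))=e(\m)$.

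Fix an ultrafilter containing all the sets $\{F\mid F\supseteq F_0\}$. {\it Statements involving $F$ are understood to hold for almost all $F$.} In particular, a bounded integer function of $F$ is constant. Let $\bB$ be the ultraproduct of the $B_F$, and put
$$\ii=\{b\in\bB\mid\text{for each }t,\ b_F\in\ol{\n_F^t}\text{ for almost all }F\}.$$

Suppose that a quotient $(R,\n)$ of $\bB$ by an ideal contained in $\ii$ is a singularity of dimension $d$. For a primary ideal $J$ of $R$, let $J_F\subseteq B_F$ be generated by lifts of finitely many generators of $J$. Let $\n^t\subseteq J$. The $t$-th powers of $d$ generators of a reduction of $\n_F$ lie in $J_F+\ol{\n_F^{t+1}}$, so $\n_F^t\subseteq\ol{J_F}$ by (\ref{nak}). Hence $\ol{J_F}$ contains the components of any given lift of an element of $J$. It is therefore independent of the choices, and $e(J_F)$ is bounded. In particular, each s.o.p.\ $\by$ of $R$ lifts to systems of parameters $\by_F$ of constant multiplicity $e'(\by)$, and $e'(\by)$ depends only on the ideal $(\by)$.

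\begin{lemma}\label{transfer}
In this situation, assume that $\Delta(\by)=e(\by)-e'(\by)$ is non-negative for all $\by$ or non-positive for all $\by$, and that it vanishes for one $\by$. Then $\Delta=0$, and there is a scalar extension $A\to R$.
\end{lemma}

\begin{proof}
The function $\Delta$ turns products in any one entry into sums. Let $\Delta(\bw)=0$, and let $w_1,\ldots,w_{d-1},y$ be an s.o.p. For large $n$ we have $w_d^n\equiv yh$ modulo $(w_1,\ldots,w_{d-1})$, with $h\in\n$. So
$$\Delta(w_1,\ldots,w_{d-1},y)+\Delta(w_1,\ldots,w_{d-1},h)=n\Delta(\bw)=0,$$
and both terms vanish. By prime avoidance, any two systems of parameters are joined by a sequence of changes of one entry. Thus $\Delta=0$.

The assignment $J\mapsto\ol{J_F}$ respects sums and products up to integral closure, hence also reductions. So a joint reduction of $J_1,\ldots,J_d$ lifts to a joint reduction of the $\ol{J_{i,F}}$. By (M2) and $\Delta=0$, the assignment preserves mixed multiplicities.

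Let $\Phi(I)$ be the image in $R$ of the ultraproduct of the $\Phi_F(I)$. It is a proper ideal, and it contains $\n^{e(I)}$ by Lemma \ref{power}. Including $d$ generators of a reduction of $\Phi_F(I)$ among the chosen lifts shows that $\ol{\Phi(I)_F}=\Phi_F(I)$. So Theorem \ref{rigid} applies to $\Phi$.
\end{proof}

In the next three lemmas all $B_F$ have residue field $\C$, and we fix coefficient fields. Let $K\subseteq\bB$ be the ultrapower of $\C$, and put $R=\bB/\ii$. We divide by integral closures of powers because the embedding dimensions of the $B_F$ are not known to be bounded.

\begin{lemma}\label{limit}
The ring $R$ is a singularity of dimension $d$ with residue field $K$, and $e(\by)\le e'(\by)$ for every s.o.p.\ $\by$.
\end{lemma}

\begin{proof}
The ring $R$ is local, and it is reduced because $\ii$ is radical. Let $\by_F$ be systems of parameters of constant multiplicity $e$, for example minimal reductions of $\n_F$. Then $B_F$ is finite and torsion-free of rank $e$ over $S_F=\C[[\by_F]]$. Each $b\in B_F$ is a root of its characteristic polynomial $Z^e+a_1Z^{e-1}+\cdots+a_e\in S_F[Z]$, and
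\begin{equation}\label{char}
b\in\ol{(\by_F)^t}\quad\Longleftrightarrow\quad\mathrm{ord}\,a_i\ge it\ \text{ for all }i.
\end{equation}
Indeed, the right side gives an equation of integral dependence. Conversely, the eigenvalues of $b$ satisfy every equation of $b$ over $S_F$, so they have value at least $t$ under any extension of the order valuation.

By Lemma \ref{power}, the ideals $\ol{(\by_F)^t}$ also define $\ii$. By (\ref{char}), the image in $R$ of the ultraproduct of the $S_F$ is a power series ring $S=K[[\by]]$. Multiplying $b$ by $q\in S_F$ multiplies $a_i$ by $q^i$, so (\ref{char}) also shows that $R$ is torsion-free over $S$.

Every element of $R$ is a root of the limit of its characteristic polynomials, which is monic of degree $e$ over $S$. A finitely generated subalgebra of $R\otimes_S\mathrm{Frac}\,S$ is finite and reduced in characteristic zero, so it has a primitive element. Hence $R\otimes_S\mathrm{Frac}\,S$ is an \'etale algebra of degree at most $e$. The integral closure of $S$ in it is finite over $S$ and contains $R$. So $R$ is a singularity of dimension $d$, and $e(\by)=\mathrm{rank}_SR\le e$.
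\end{proof}

\begin{lemma}\label{noloss}
One has $e(\by)=e'(\by)$ for every s.o.p.\ $\by$ of $R$, and there is a scalar extension $A\to R$.
\end{lemma}

\begin{proof}
By Lemmas \ref{transfer} and \ref{limit}, it suffices to find one s.o.p.\ with $e\ge e'$. Take a transversal sequence $\bx$ of length $d-1$ in $A$, a chain $(I_j)$ as in Proposition \ref{chain}(i), and $N>\deg_\bx(I_s)$. Put $Q_F=\Phi_F(\m)$. Finitely many applications of Lemma \ref{one} and of the argument for (\ref{prod}) show that the $\Phi_F(I_j)$ decrease, and that
$$\Phi_F(I_s)=\ol{Q_F\Phi_F(I_0)},\qquad\Phi_F((x_i)+\m^N)=\ol{(y_{i,F})+Q_F^N}$$
for some $y_{i,F}\in\n_F$. By Lemma \ref{degree}, $\deg_{\by_F}(\Phi_F(I_j))=\deg_\bx(I_j)$. So Proposition \ref{chain}(ii) applies to $\by_F=y_{1,F},\ldots,y_{d-1,F}$.

Choose $h_{j,F}\in\Phi_F(I_j)$ at which all the valuations $v_\p$ of the curve $\by_F$ take their least values. These values, and the number $r$ of the valuations, are at most $\deg_\bx(I_s)$, hence constant. Taking limits gives valuations $v_1,\ldots,v_r:R\to\mathbb N\cup\{\infty\}$. The prime $\p_i=v_i^{-1}(\infty)$ contains $\by$ but not $h_0$. Since $\by,h_0$ is an s.o.p.\ of $R$ by the proof of Lemma \ref{limit}, $\p_i$ is a minimal prime of $(\by)$.

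By Proposition \ref{chain}(ii), for each $i$ there is $j$ such that $v_i(h_{j+1})-v_i(h_j)=1$, while this difference is zero for the other valuations. So $v_i=v_{\p_i}$, and the $\p_i$ are distinct. The associativity formula gives
$$e(\by,h_0)\ge\sum_iv_i(h_0)=e'(\by,h_0).\qedhere$$
\end{proof}

\begin{lemma}\label{jets}
Assume that $A$ is isolated. Then almost all $B_F$ are reduced, and for each $t$ the ring $R/\n^t$ is the ultraproduct of the rings $B_F/\n_F^t$.
\end{lemma}

\begin{proof}
By Lemma \ref{noloss}, $R$ is a normal isolated singularity. Let $\by$ be an s.o.p., and let $z\in R$ be a primitive element for $R$ over $K[[\by]]$, with minimal polynomial $\chi$. Since $e(\by)=e'(\by)$, the polynomial $\chi$ is the limit of the characteristic polynomials $\chi_F$ of $z_F$ over $S_F=\C[[\by_F]]$. So the discriminants of the $\chi_F$ are nonzero and have bounded order. It follows that $B_F$ is reduced and has the same total quotient ring as $S_F[z_F]$. Euler's formula for the trace dual gives $\chi_F'(z_F)B_F\subseteq S_F[z_F]$. Thus multiplication by $\chi_F'(z_F)$ factors through a free $S_F$-module, and it annihilates $H^i_{\n_F}(B_F)$ for $i<d$.

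For each non-maximal prime $\p$ of $R$ we can arrange that $\chi'(z)\notin\p$. Take for $\by$ and $z$ general $K$-linear combinations of generators of $\n$. The module of continuous differentials is free of rank $d$ at $\p$, so $R$ is unramified over $K[[\by]]$ there. The ring $R$ is regular, hence flat, along the fibre through $\p$, and $z$ separates the geometric points of that fibre. So the value of $z$ at $\p$ is a simple root of its characteristic polynomial. This shows that $z$ is primitive and that $\chi'(z)\notin\p$.

Consequently finitely many elements $\chi'(z)$ generate an ideal containing a power of $\n$. Its $d$-th power contains an s.o.p.\ $\bg$ with lifts in $\fa(B_F)$. We claim that
\begin{equation}\label{kernel}
\ii\subseteq(\bg)^t\,\bB\quad\text{for all }t.
\end{equation}
We work in $B_F$ and omit the index $F$ from elements. For $\Lambda\subset\{1,\ldots,d\}$, $i\notin\Lambda$ and positive exponents, we have
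\begin{equation}\label{strip}
(g_j^{t_j}\mid j\in\Lambda):g_i^s\ \subseteq\ (g_j^{t_j-1}\mid j\in\Lambda).
\end{equation}
For $\Lambda=\emptyset$ this holds because $B_F$ is unmixed. Otherwise let $v$ lie in the left side, and fix $j\in\Lambda$. By (\ref{colon}), $g_jv\in(g_l^{t_l}\mid l\in\Lambda)$. So $v-g_j^{t_j-1}v'$ lies in $(g_l^{t_l}\mid l\in\Lambda,\ l\ne j):g_j$ for some $v'$, and induction proves (\ref{strip}).

Now let $f\in\ii$, $N=t+d$ and $S_F=\C[[\bg]]$. Let $\delta\in S_F$ be the discriminant of a primitive element as above. For every $S_F$-linear map $\eta:B_F\to S_F$ there is $b\in B_F$ with $\delta\eta(f)=\mathrm{Tr}(bf)$. By (\ref{char}), the order of this trace exceeds any given bound, uniformly in $b$. As $\delta$ has bounded order, $\eta(f)\in(g_1^N,\ldots,g_d^N)$ for all $\eta$.

The Matlis dual of $H^d_{\n_F}(B_F)=B_F\otimes_{S_F}H^d_{(\bg)}(S_F)$ is $\mathrm{Hom}_{S_F}(B_F,S_F)$. So the class of $f/(g_1\cdots g_d)^N$ in this module is zero. That is,
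$$(g_1\cdots g_d)^sf\in(g_1^{N+s},\ldots,g_d^{N+s})$$
for some $s\ge1$, which may depend on $F$. Cancel the factors $g_i^s$ one at a time by means of (\ref{strip}). Each step lowers the $i$-th exponent by $s$ and the others by one. We arrive at $f\in(g_1^{N-d+1},\ldots,g_d^{N-d+1})$, which proves (\ref{kernel}).

By (\ref{kernel}), the maximal ideal of $\bB$ is generated by $\bg$ and lifts of generators of $\n$. As it is finitely generated, its $t$-th power is the ultraproduct of the $\n_F^t$. This power contains $\ii$, again by (\ref{kernel}), and the lemma follows.
\end{proof}

We use the following determinacy theorem of Hironaka \cite{Hi} and Cutkosky and Srinivasan \cite{CS}. For a reduced equidimensional isolated singularity $(A,\m)$ over $\C$, there is $t$ with this property: if $(B,\n)$ is a reduced equidimensional complete local $\C$-algebra of the same dimension and $B/\n^t\cong A/\m^t$ over $\C$, then $B\cong A$ over $\C$.

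\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $A=(A_0)_\C$ with $A_0=\Qb[[T]]/\mathfrak b$. Then $A_0$ is normal and isolated, and $\Sigma(A_0)\subseteq\Sigma(A)$. Suppose that no polynomial has the stated property. Then for each finite set $F$ of primary ideals of $A_0$ we can choose $B_F$ and $\Phi_F$ as above, with residue field $\C$ and $B_F\not\cong A$.

Lemma \ref{noloss} gives a scalar extension $\sigma:A_0\to R$. As $R$ is a domain, $\sigma$ maps $\Qb$ onto the constant subfield $\Qb\subset K$, by some automorphism $\gamma$. Put $A^\gamma=\C[[T]]/(\mathfrak b^\gamma)$. Extending $\gamma$ to $\C$ shows that $A^\gamma\cong A$ as rings. Let $t\ge2$ be a determinacy order for $A^\gamma$. Send each variable $T_i$ to a lift of $\sigma(T_i)$. By Lemma \ref{jets}, this defines surjections of $\C$-algebras
$$A^\gamma/(T)^t\longrightarrow B_F/\n_F^t,$$
and both sides have length $\ell(R/\n^t)$. So these maps are isomorphisms. Since $B_F$ is reduced and equidimensional, $B_F\cong A^\gamma\cong A$, a contradiction.

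Conversely, let $P$ have the stated property. By Artin's algebraization theorem for isolated singularities \cite[Theorem 3.8]{Ar}, $A$ is the completion of an integral affine complex variety at a point. The polynomial $P$ is determined by the multiplicities of finitely many products $J$ of the ideals that define it. Spread out the variety, the point and the ideals over a finitely generated $\Qb$-subalgebra of $\C$. After inverting an element, the fibres are geometrically integral and the graded rings $\bigoplus_nJ^n/J^{n+1}$ are flat. The Hilbert--Samuel function of each $J$ is then the same in all fibres. A fibre over a $\Qb$-point gives a singularity $B$ defined over $\Qb$ with $P\in\Sigma(B)$. So $A\cong B$.

(ii) Take $B_F=B$ for all $F$, and let $K$ be the ultrapower of $k$. Let $\n_B$ be the maximal ideal of $B$, and put $R=B_K$. The ultrapower of $B/\n_B^t$ is $R/\n^t$. This gives a map $\bB\to R$ with kernel inside $\ii$. It is onto, since a power series over $W(K)$ can be lifted coefficient by coefficient.

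Let $\by$ be an s.o.p.\ of $R$ and fix $n$. Working modulo a large power of the maximal ideal and using Nakayama's lemma, we find
$$\ell(R/(y_1^n,\ldots,y_d^n))=\ell(B/(y_{1,F}^n,\ldots,y_{d,F}^n))\ge n^de'(\by).$$
Lech's limit formula gives $e(\by)\ge e'(\by)$. Equality holds when $\by$ comes from $B$. So Lemma \ref{transfer} gives a scalar extension $\sigma:A\to B_K$.

Let $k$ be algebraic over its prime field. Then $\sigma$ maps $W(k)$ to $W(k)$ through an automorphism of $k$, and after twisting $A$ we may assume that $\sigma$ is $W(k)$-linear. The algebra $A/\m^t$ is finitely presented, so its map to the ultrapower of $B/\n_B^t$ comes from $W(k)$-algebra maps $A/\m^t\to B/\n_B^t$. Almost all of these are onto, and the lengths agree. Hence $A/\m^t\cong B/\n_B^t$ for every $t$. For such residue fields this implies $A\cong B$, by a theorem of van den Dries \cite{vdD}.

Let $k$ be uncountable. Write $A=(A_0)_k$ and $B=(B_0)_k$, where $A_0$ and $B_0$ have a countable algebraically closed residue field $k_0\subset k$. All Artinian quotients of $A_0$ are countable. So $\sigma$ maps $A_0$ into $(B_0)_{k_1}$ for a countable algebraically closed field $k_1$ with $k_0\subseteq k_1\subset K$. This map is a scalar extension, by faithfully flat descent. Embedding $k_1$ in $k$ over $k_0$, we get a scalar extension $A_0\to B$. Thus $B\cong(A_0)_k$, formed along some embedding $k_0\to k$. Any two such embeddings differ by an automorphism of $k$. Hence $B\cong A$.
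\end{proof}

\begin{remark}\label{dimtwo}
Both parts of Theorem \ref{main} fail for $d=2$. On a rational surface singularity, the integrally closed primary ideals correspond to the anti-nef exceptional cycles on resolutions, and $e(I,J)=-Z_I\cdot Z_J$ \cite{Li}. So over $\C$ the set $\Sigma(A)$ depends only on the weighted dual graph of the minimal resolution. Take a rational $(-4)$-curve met by four disjoint rational $(-2)$-curves. The resulting singularities are rational, and the $j$-invariant of the four intersection points is arbitrary. Distinct values $j\in\mathbb Q$ give non-isomorphic rings, defined over $\Qb$, with the same $\Sigma$.
\end{remark}

\begin{remark}
In the proof of (i) it is enough to choose $B_F$ not isomorphic over $\C$ to any conjugate $A^\gamma$. Thus $P$ can be chosen so that every $B$ with $P\in\Sigma(B)$ is isomorphic to a Galois conjugate of $A$ as a $\C$-algebra. This is the most one can ask, because conjugation preserves lengths. The argument is by compactness, and it gives no bound on the number of ideals that enter $P$.
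\end{remark}

\end{document}
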